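# Leading Ruelle resonances of an Anosov flow on an arbitrary vector bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ruelle resonances of a smooth lift of an Anosov flow to a vector bundle lie on or to the left of a vertical line given by a subadditive pressure. We compute the algebraic multiplicity of every point of this line from the top Oseledets bundles of the equilibrium states, and we prove that there are finitely many ergodic ones. No transitivity, orientability, domination or bunching is assumed. For differential forms, this decides in every degree whether the pressure of the largest Lyapunov exponents is a resonance. The critical axis can lie strictly to its left.

## 1. Introduction

Let $\mathcal M$ be a closed connected Riemannian manifold of dimension $n$, carrying a $C^\infty$ flow $\varphi_t$ with generator $X$. Let $\mathcal E\to\mathcal M$ be a smooth Hermitian vector bundle. A *smooth lift* of the flow is a $C^\infty$ family of linear isomorphisms $A_t(x):\mathcal E_x\to\mathcal E_{\varphi_tx}$ with $A_{t+t'}(x)=A_t(\varphi_{t'}x)A_{t'}(x)$.

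**Assumption 1.** The flow is Anosov, with stable and unstable bundles $E_s,E_u$ of dimensions $d_s,d_u$, and $A$ is a smooth lift.

### 1.1. Leading resonances

The formula $(e^{t\mathbf P}u)(\varphi_tx)=A_t(x)u(x)$ defines a first order operator $\mathbf P$. Its resolvent continues meromorphically to $\mathbb C$ as an operator $C^\infty\to\mathcal D'$ [FS, DZ], and the poles are the *Ruelle resonances*. We write $m(\lambda)$ for the algebraic multiplicity, that is, the rank of the residue at $\lambda$. It is $0$ if $\lambda$ is not a resonance.

Humbert [H1] studied $\mathbf P=-\mathcal L_X+V$, with $V$ smooth and real, on $k$-forms annihilated by $\iota_X$. For transitive flows with orientable $E_s$ and $E_u$, he located the *critical axis* (the vertical line through the supremum of the real parts of the resonances) for $k=0$ and $k=d_s$, and he proved that the first resonance is simple. For other $k$ he obtained the bound $P(V)-\delta$ for some $\delta>0$, where $P$ is the topological pressure. He suggested in [H1, Figure 1] that these axes should be related to the pressure of the largest Lyapunov exponents.

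For an ergodic probability measure $\mu$, let $h(\mu)$ be its entropy, $\chi(\mu)$ the top Lyapunov exponent of $A$, and $F_\mu(x)\subset\mathcal E_x$ the corresponding Oseledets space. With $J^s=\frac{d}{dt}\log|\det d\varphi_t|_{E_s}|\,\big|_{t=0}$, put
$$P(A)=\sup_{\mu\text{ ergodic}}\Big(h(\mu)+\chi(\mu)+\int J^s\,d\mu\Big).\tag{1.1}$$

Choose a maximal chain of $\mu$-measurable invariant complex subbundles of $F_\mu$, and call its successive quotients the *composition factors*. For $\theta\in\mathbb R$, a factor is *$\theta$-positive* if it is a line bundle with a measurable nowhere vanishing section $\xi$ such that, for every $t$ and almost every $x$,
$$A_t(x)\xi(x)\in e^{i\theta t}\,\mathbb R_{>0}\,\xi(\varphi_tx).$$
Let $m_\mu(\theta)$ be the number of $\theta$-positive factors. It does not depend on the chain (§2.2).

**Theorem 1.** *Under Assumption 1:*

1. *The supremum (1.1) is attained, and only by finitely many ergodic measures $\mu_1,\dots,\mu_l$.*
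2. *There is no resonance with $\operatorname{Re}\lambda>P(A)$.*
3. *For every $\theta\in\mathbb R$,*
$$m\big(P(A)+i\theta\big)=\sum_{j=1}^l m_{\mu_j}(\theta).\tag{1.2}$$

Part 2 is the expected bound. Variational bounds of this type for hyperbolic maps appear in Baladi–Tsujii [BT]. The main assertions are parts 1 and 3.

The earlier descriptions of the leading spectrum that we know of rely on a uniformly dominant line bundle or on a unitary structure. Besides [H1], we mention Gouëzel–Liverani [GL] for hyperbolic maps, Guedes Bonthonneau–Lefeuvre–Weich [GLW] for Anosov representations, and Humbert [H2, Proposition 3.1]. The last of these treats one intermediate degree for partially hyperbolic Anosov diffeomorphisms.

The finite-dimensional ancestor of (1.2) is due to Protasov [Pr2]. For an irreducible finite family of real matrices, he related the existence of a common invariant cone to the equality between the $L^1$ joint spectral radius and the leading eigenvalue of the mean.

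### 1.2. Critical axes for forms

Let $\mathrm{Res}_k$ be the set of resonances of $-\mathcal L_X+V$ on $k$-forms annihilated by $\iota_X$, for $0\le k\le n-1$. Let $\ell_1(\mu)\le\dots\le\ell_{n-1}(\mu)$ be the Lyapunov exponents of $d\varphi_t$ on $E_s\oplus E_u$, and put
$$P_k(V)=\sup_{\mu\text{ ergodic}}\Big(h(\mu)+\int V\,d\mu-\sum_{\min(k,d_s)<i\le\max(k,d_s)}|\ell_i(\mu)|\Big).$$

**Theorem 2.** *Let $\varphi_t$ be a smooth Anosov flow and $V$ a smooth real potential.*

1. *For every $k$, $\mathrm{Res}_k\subset\{\operatorname{Re}\lambda\le P_k(V)\}$, and the multiplicities on the boundary line are given by (1.2). If $\vartheta$ is a rate of hyperbolicity, then $P_k(V)\le P(V)-|k-d_s|\vartheta$.*
2. *Suppose that $\ell_k<\ell_{k+1}$ for each ergodic measure realizing $P_k(V)$. Then $m(P_k(V))$ is the number of these measures for which the sum of the Oseledets spaces of $\ell_1,\dots,\ell_k$ has a measurable invariant orientation.*
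3. *Suppose that the flow is transitive and that $E_s\oplus E_u=G\oplus G'$ is an invariant splitting with $\dim G=k$ and $G'$ dominating $G$. (Such a splitting always exists for $k=0,d_s,n-1$.) Define $J^G$ as $J^s$, with $G$ in place of $E_s$. Then $P_k(V)=P(V+J^s-J^G)$, and every resonance with this real part has algebraic multiplicity one. The number $P_k(V)$ is a resonance if and only if $G$ is orientable. If the flow is mixing, no other point of the line is a resonance.*
4. *For the geodesic flow of a closed oriented hyperbolic $3$-manifold, $\sup\operatorname{Re}\mathrm{Res}_1<P_1(0)=1$ when $V=0$.*

Part 3 contains the location, the simplicity and the absence of Jordan blocks proved in [H1]. It also shows that orientability is necessary there. Part 4 shows that the critical axis is not always given by $P_k(V)$, even under the assumptions of [H1].

**Remark 1.** For $k=0$ we obtain $P(V+J^s)$, whereas [H1] writes $P(V+J^u)$ with $J^u=-\frac d{dt}\log|\det d\varphi_t|_{E_u}|\,\big|_{t=0}$. The two agree if $V=0$ or if the flow preserves a volume, and time reversal exchanges them. The potential $V=-\operatorname{div}X$, for which the first resonance of $-X+V$ is $0$, confirms that $J^s$ is the one to use here.

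**Remark 2.** When (1.2) vanishes for all $\theta$, we do not locate the critical axis. For a constant time suspension it is then strictly to the left of $P(A)$, since the resonance set is discrete and periodic in the imaginary direction. In general, excluding accumulation on the line at infinity is a spectral gap problem, which we do not address.

### 1.3. Equilibrium states

**Corollary 1.** *Under Assumption 1, only finitely many ergodic measures maximize $h(\mu)+\chi(\mu)$. In Theorem 1, neither $l$ nor $m(P(A))$ can be bounded in terms of the rank of $\mathcal E$, even for transitive flows and bundles of rank two.*

Finiteness was proved by Feng–Käenmäki [FK] for locally constant cocycles. For fiber-bunched cocycles there are results of Bochi–Garibaldi [BG], Park [Pa] and Butler–Park [BP], under irreducibility, typicality or in dimension two. Here smoothness replaces bunching.

### 1.4. Complex potential

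Let $\mathbf P=-X+V+iU$ act on functions, with $U,V$ smooth and real. Theorem 1 says that $m(P(V+J^s)+i\theta)$ is the number of ergodic equilibrium states of $V+J^s$ for which the equation
$$f(\varphi_tx)=\exp\Big(i\int_0^t(U(\varphi_{t'}x)-\theta)\,dt'\Big)f(x)$$
has a measurable solution of modulus one. This extends [H1, Corollary 3] to non-transitive flows, with multiplicities.

**Outline of article.**

- Section 2 collects the tools.
- Section 3 proves an abstract form of Theorem 1 for a finite family of operators with small essential norms.
- Section 4 builds such a family from the flow and proves Theorem 1. We use smooth cutoffs, because equilibrium states may be carried by the boundary of a Markov partition.
- Section 5 proves Theorem 2, and Section 6 proves Corollary 1.

## 2. Preliminaries

### 2.1. Anisotropic spaces

Let $E_u^*$ and $E_s^*$ be the annihilators of $E_u\oplus\mathbb RX$ and $E_s\oplus\mathbb RX$. Let $\Phi_t$ be the symplectic lift of the flow. Faure and Sjöstrand [FS, Lemma 1.2] construct an order function $\mathfrak m$ with values in $[-1,1]$, equal to $-1$ near $E_u^*$ and to $1$ near $E_s^*$, and an escape function $\mathcal G=\mathfrak m\log|\zeta|+O(1)$. For large $|\zeta|$, the function $\mathcal G$ is non-increasing along $\Phi_t$, and it decreases at a uniform rate on a conic neighborhood of $E_u^*\oplus E_s^*$.

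Put $\mathcal H^r=\hat A_r^{-1}L^2(\mathcal M,\mathcal E)$, where $\hat A_r$ is an invertible quantization of $e^{r\mathcal G}$. We use the following facts ([FS], and [DZ] for bundles).

- **(A1)** Multiplication by a smooth function, and $e^{t\mathbf P}$ for $t\geq0$, are bounded on $\mathcal H^r$.
- **(A2)** Given $\lambda$, for $r$ large and then $k$ large, $m(\lambda)$ is the dimension of the kernel of $(\mathbf P-\lambda)^k$ in $\mathcal H^r$.
- **(A3)** Elements of $\mathcal H^r$ are microlocally $H^r$ on a fixed conic neighborhood of $E_s^*$. Every $u\in H^{-r}$ with $\mathrm{WF}(u)\subset E_u^*$ belongs to $\mathcal H^r$.

We write $\|\cdot\|_{\rm ess}$ for the distance to the compact operators. The next estimate is the usual one from [FRS, FS].

**Lemma 2.1.** *Let $\epsilon>0$, $b\in C_c^\infty((\epsilon,\infty)\times\mathcal M)$ and $Ku=\int e^{t\mathbf P}(b(t,\cdot)u)\,dt$. Then $\|K\|_{\rm ess}\le Ce^{-cr}$ on $\mathcal H^r$, with $C,c>0$ independent of $r$.*

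*Proof.* Take $\Pi\in\Psi^0$ with symbol $\pi$ in $[0,1]$, microlocally the identity near $E_u^*\oplus E_s^*=\{\zeta(X)=0\}$. Choose it so that $\mathcal G\circ\Phi_t-\mathcal G\le-c$ on its microsupport for $t\geq\epsilon$ in the support of $b$ and large $|\zeta|$. Integration by parts in $t$ shows that $K(1-\Pi)$ is smoothing.

By Egorov's theorem, $\hat A_re^{t\mathbf P}b(t,\cdot)\Pi\hat A_r^{-1}=e^{t\mathbf P}Q_t$, where $Q_t$ has order zero and principal symbol $e^{r(\mathcal G\circ\Phi_t-\mathcal G)}b\pi$. Hence $Q_t$ is the sum of an operator of $L^2$ norm at most $2e^{-cr}\sup|b|$ and a smoothing operator, locally uniformly in $t$. Integrate in $t$. ∎

### 2.2. Measurable cocycles

Consider a measurable cocycle of isomorphisms of a finite-dimensional complex bundle $F$ over an invertible ergodic system. Invariant measurable subbundles have constant rank, and modulo null sets they form a modular lattice. By the Jordan–Hölder theorem, the composition factors are well defined up to isomorphism and order.

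Let $\operatorname{pos}(F)$ be the number of factors that are *positive lines*, meaning line bundles with a nowhere vanishing measurable section that is sent to a positive multiple of itself. This number is additive in exact sequences. It is unchanged by inducing, by suspending, and by multiplying the cocycle by a positive function. It cannot decrease in an ergodic extension of the base.

Poincaré recurrence gives the following fact.

- **(R)** If $F$ has a single Lyapunov exponent $\chi$, then for *any* measurable norm on $F$ or on a quotient of $F$, nonzero vectors have upper exponential growth rate at least $\chi$.

### 2.3. Thermodynamical formalism for operators

Let $I$ be a finite alphabet and $\sigma$ the shift on $\Omega=I^{\mathbb Z}$. Let $T=(T_a)_{a\in I}$ be bounded operators on a separable Hilbert space $\mathcal H$. For a word $w=a_0\cdots a_{n-1}$ put $T_w=T_{a_{n-1}}\cdots T_{a_0}$, and put $T^n_\omega=T_{\omega_0\cdots\omega_{n-1}}$. For an invariant probability measure $\nu$, define
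$$\rho(T)=\lim_n\Big(\sum_{|w|=n}\|T_w\|\Big)^{1/n},\qquad \chi_T(\nu)=\lim_n\frac1n\int\log\|T^n_\omega\|\,d\nu,\qquad \kappa_T(\nu)=\int\log\|T_{\omega_0}\|_{\rm ess}\,d\nu.$$
The subadditive variational principle [CFH, Theorem 1.1], upper semicontinuity and the ergodic decomposition give
$$\log\rho(T)=\max_{\nu\text{ ergodic}}\big(h(\nu)+\chi_T(\nu)\big).\tag{2.1}$$
Jensen's inequality gives
$$h(\nu)+\kappa_T(\nu)\le\log\sum_a\|T_a\|_{\rm ess}.\tag{2.2}$$

Suppose that $\nu$ is ergodic and $\chi_T(\nu)>\kappa_T(\nu)$. The semi-invertible Oseledets theorem [GQ, Theorem A] provides a measurable splitting into closed subspaces $\mathcal H=Y(\omega)\oplus Z(\omega)$ with
$$0<\dim Y<\infty,\qquad T_{\omega_0}Y(\omega)=Y(\sigma\omega),\qquad T_{\omega_0}Z(\omega)\subset Z(\sigma\omega).$$
Nonzero vectors of $Y$ grow at the rate $\chi_T(\nu)$, and vectors of $Z$ grow at most at a fixed smaller rate. Moreover,
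$$Y(\omega)=\Big\{u_0:\ \exists (u_{-n})_{n\geq1},\ T_{\omega_{-n}}u_{-n}=u_{-n+1},\ \limsup_n\tfrac1n\log\|u_{-n}\|\le-\chi_T(\nu)\Big\}.\tag{2.3}$$

The inclusion $\subset$ is the two-sided Oseledets theorem for $T|_Y$. Its inverse is log-integrable, because $T$ is bounded and $\log|\det T|_Y|$ has a finite mean. For the other inclusion, let $\Pi_Z$ be the projection onto $Z$. By uniform boundedness, $\sup_ne^{-n\chi'}\|T^n_\omega\Pi_Z(\omega)\|$ is finite almost everywhere for some $\chi'<\chi_T(\nu)$. Apply this at times $n$ when $\sigma^{-n}\omega$ returns to a set on which the supremum is bounded. We get $\Pi_Zu_0=0$.

In particular, $Y(\omega)$ depends only on the past $\omega^-=(\omega_k)_{k<0}$.

### 2.4. Cross-sections

Fix a small $L>0$. As in [Bo], choose disjoint closed smooth discs $S_i$ of diameter less than $L$, uniformly transverse to $X$, with union $S$. Choose also $q\in C_c^\infty(\operatorname{int}S,[0,1])$, extended by zero to $\mathcal M$, so that:

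- every orbit segment of length $L$ meets $\{q=1\}$;
- every orbit segment of length $2L$ meets each $S_i$ at most once.

Let $4\epsilon>0$ be smaller than all return times to $S$. For $y\in S_i$, let $W(y)$ be the intersection of $S_i$ with the local weak unstable manifold of $y$. A *chain* is a sequence $y_k\in S$ with $y_{k+1}=\varphi_{t_k}y_k$ and $0<t_k\le L$. Its *itinerary* is the corresponding sequence of discs. For $L$ small, hyperbolicity gives the following standard properties.

- **(S1)** A bi-infinite chain is determined by its itinerary. If two chains indexed by $k\le0$ have the same itinerary, then $y_0'\in W(y_0)$.
- **(S2)** If two chains indexed by $0\le k\le n$ have the same itinerary and $y_0'\in W(y_0)$, then $y_k'\in W(y_k)$ and $d(y_k,y_k')\le Ce^{-c(n-k)}$.
- **(S3)** Each disc has coordinates $(x',x'')\in\mathbb R^{d_u}\times\mathbb R^{d_s}$ in which every $W(y)$ is a smooth graph over $x'$. When $x'$ is extended to the flow box as a flow-invariant map, the conormals to its fibres lie in the cone of (A3).

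## 3. Families of operators at critical growth

In this section we assume
$$\rho(T)\le1,\qquad\sum_a\|T_a\|_{\rm ess}<1,\qquad\text{and we put }\ \mathcal T=\sum_aT_a.$$
These assumptions pass to closed invariant subspaces and to their quotients. The family is *critical* if $\rho(T)=1$. An ergodic $\nu$ is *maximal* if $h(\nu)+\chi_T(\nu)=0$. By (2.2), a maximal $\nu$ has a top bundle $Y_\nu$. We set $Y_\nu=0$ for all other ergodic $\nu$. Write $g_a(\omega^-)=\nu(\omega_0=a\mid\omega^-)$ and $g(\omega)=g_{\omega_0}(\omega^-)$.

**Proposition 3.1.** *There are finitely many maximal measures. For each of them, $T_{\omega_0}/g(\omega)$ is unitary on every composition factor of $Y_\nu$, for a measurable Hermitian metric. The algebraic multiplicity of $1$ as an eigenvalue of $\mathcal T$ is $\sum_\nu\operatorname{pos}(Y_\nu)$.*

The invariant norm below is an infinite-dimensional version of Protasov's [Pr1], obtained by a limit of Patterson type. The reduction to blocks is modelled on [FK]. Step 4 combines Ledrappier's use of Jensen's inequality [Le] with a comparison of norms and determinants, in the spirit of [MS].

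*Proof.* Write $T_a=K_a+Q_a$, with $K_a$ of finite rank and $\alpha:=\sum\|Q_a\|<1$.

**Step 1. Both sides are additive.** Let $\mathcal H'$ be a closed invariant subspace and $\pi:\mathcal H\to\mathcal H''$ the quotient map. The multiplicity of $1$ is additive, because $\|\mathcal T\|_{\rm ess}<1$. We claim that
$$0\to Y'_\nu\to Y_\nu\to Y''_\nu\to0$$
is exact for each ergodic $\nu$.

If $\nu$ is not maximal for $\mathcal H$, all three spaces vanish. Otherwise, each of the three is described by (2.3) with $-\chi_T(\nu)=h(\nu)$, including when it is zero. The rank of $Y_\nu\cap\mathcal H'$ is non-decreasing along orbits, hence constant. So the backward orbits of its vectors stay in $\mathcal H'$, and $Y_\nu\cap\mathcal H'=Y'_\nu$. Also $\pi Y_\nu\subset Y''_\nu$ by (2.3). Finally, $\mathcal H''=\pi Y_\nu+\pi Z$, and the vectors of $\pi Z$ grow at a rate smaller than $-h(\nu)$. Hence $\dim Y''_\nu\le\dim\pi Y_\nu$, which proves the claim.

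**Step 2. A critical family has an invariant seminorm.** This means a nonzero continuous seminorm $N$ with
$$N(u)=\sum_aN(T_au).\tag{3.1}$$
Let $e_1,\dots,e_d$ be an orthonormal basis of the sum of the ranges of the $K_a$. For $0<s<1$ put
$$N_s(u)=\sum_ws^{|w|}\|T_wu\|,\qquad \Theta(s)=\sum_jN_s(e_j).$$
Expand a product according to the first finite rank factor that is applied:
$$T_w=Q_w+\sum_{w=w'aw''}T_{w''}K_aQ_{w'}.$$
Since $\sum_{|w'|=k}\|Q_{w'}\|\le\alpha^k$, this gives
$$\sum_ws^{|w|}\|T_w\|\le C(1+\Theta(s)).$$
By submultiplicativity and criticality, the left side is at least $(1-s)^{-1}$. So $\Theta(s)\to\infty$ as $s\to1$, and the seminorms $N_s/\Theta(s)$ are uniformly bounded by a multiple of $\|\cdot\|$. A subsequence converges pointwise to a seminorm $N$ with $\sum_jN(e_j)=1$. The identity $N_s(u)=\|u\|+s\sum_aN_s(T_au)$ gives (3.1).

Conversely, a nonzero continuous seminorm satisfying (3.1) forces criticality. Its kernel is closed and invariant, and the quotient by the kernel is critical.

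**Step 3. Reduction to a block.** Consider a finite chain of closed invariant subspaces from $\mathcal H$ to $0$. Let $\Pi_j$ be the orthogonal projections onto the successive differences. If the $j$-th quotient is critical, then
$$1\le\sum_a\|\Pi_jT_a\Pi_j\|\le\alpha+\sum_a\|\Pi_jK_a\Pi_j\|.$$
As $\sum_j\|\Pi_jK_a\Pi_j\|$ is at most the trace norm of $K_a$, the number of critical quotients is bounded independently of the chain.

Take a chain that maximizes this number. Refine each critical quotient by the kernel of an invariant seminorm. That kernel is not critical, by maximality. A non-critical quotient has no maximal measure and does not have the eigenvalue $1$. By Step 1, we may therefore assume:

> (∗) There is a continuous *norm* $N$ satisfying (3.1). No closed invariant subspace is critical and has a critical quotient.

For each $\delta>0$ there is then a $C$ with $\sum_a\|K_au\|\le\delta\|u\|+CN(u)$. Otherwise there would be unit vectors $u_n$ with $N(u_n)\to0$ and $\sum_a\|K_au_n\|\geq\delta$. Any weak limit point $u$ has $N(u)=0$, by weak lower semicontinuity, so $u=0$. This contradicts the compactness of the $K_a$. Taking $\delta<1-\alpha$ and iterating with (3.1), we obtain
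$$\sum_{|w|=n}\|T_wu\|\le C\|u\|\qquad\text{for all }n.\tag{3.2}$$

**Step 4. The action on the top bundle is conformal.** Let $\nu$ be maximal and $Y=Y_\nu$. We prove that for almost every $\omega^-$,
$$N(T_au)=g_a(\omega^-)N(u)\qquad\text{for all }a\in I,\ u\in Y(\omega^-).\tag{3.3}$$
Let $D$ be the real dimension of $Y$. Normalize Lebesgue measure on each fibre so that the $N$-unit ball has volume one. Let $\varsigma$ be the corresponding cone probability measure on the $N$-unit sphere. When $g_a>0$, the map $T_a:Y(\omega^-)\to Y(\omega^-a)$ is an isomorphism. Let $\delta_a$ be the $D$-th root of its Jacobian. Computing the volume of the preimage of the unit ball gives
$$\delta_a=\Big(\int N(T_au)^{-D}d\varsigma(u)\Big)^{-1/D}\le\int N(T_au)\,d\varsigma(u).$$
Equality holds only if $N(T_au)$ is constant on the sphere. By (3.1), $\sum_{g_a>0}\delta_a\le1$.

The non-positive function $\log\delta_{\omega_0}$ differs from $\frac1D\log|\det_{\mathbb R}T|_Y|$ by a measurable coboundary. Birkhoff's theorem and recurrence show that its integral is $\chi_T(\nu)$. Since $h(\nu)=-\int\log g\,d\nu$,
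$$0=h(\nu)+\chi_T(\nu)=\int\sum_{g_a>0}g_a\log\frac{\delta_a}{g_a}\,d\nu\le\int\log\sum_{g_a>0}\delta_a\,d\nu\le0.$$
All these inequalities are therefore equalities. So $\delta_a=g_a$, and $N(T_au)=g_a$ on the sphere, whenever $g_a>0$. By (3.1), $T_au=0$ for the other letters. This is (3.3).

The John ellipsoid of the $N$-unit ball of $Y$ is invariant under complex units. It defines a measurable Hermitian metric for which $T/g$ is unitary.

**Step 5. A block has exactly one maximal measure.** Existence follows from (2.1). For $u\in\mathcal H$, the formula $\nu_u[w]=N(T_wu)$ defines a finite measure on $I^{\mathbb N}$, and $\nu_{u+v}\le\nu_u+\nu_v$. Fix a maximal $\nu$, and let $\Gamma$ be the set of $\nu$-generic one-sided sequences. Then $N'(u)=\nu_u(I^{\mathbb N}\setminus\Gamma)$ is a continuous seminorm satisfying (3.1).

By (3.3), $\nu_u=N(u)\,\nu(\cdot\mid\omega^-)$ for $u\in Y_\nu(\omega^-)$. So $\ker N'$ contains $Y_\nu(\omega^-)$. It is thus nonzero, and it is critical since it carries the norm $N$. For a second maximal measure $\nu'$, the same formula shows that $N'$ is nonzero on $Y_{\nu'}$. Then $\mathcal H/\ker N'$ would be critical too, contradicting (∗).

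**Step 6. Eigenvectors of a block.** The operator $\mathcal T$ does not increase the norm $N$, so it has no Jordan block at $1$. Let $\nu$ be the maximal measure. Let $\mathcal S$ be the space of measurable sections $\xi$ of $Y$ satisfying
$$T_{\omega_0}\xi(\omega)=g(\omega)\,\xi(\sigma\omega).\tag{3.4}$$
By unitarity, $Y$ is an orthogonal sum of irreducible subbundles, and $\dim\mathcal S=\operatorname{pos}(Y)$. We construct an isomorphism $\mathcal S\to\ker(\mathcal T-1)$.

*Each $\xi\in\mathcal S$ depends only on the past.* The operator $(\mathcal U\xi)(\sigma\omega)=T_{\omega_0}\xi(\omega)/g(\omega)$ is unitary on $L^2(\nu;Y)$. Let $L^2_n$ be the subspace of sections depending only on $(\omega_k)_{k<n}$. Then $\mathcal UL^2_n\subset L^2_{n-1}$ for $n\geq1$. An element $\xi\in\mathcal S$ has constant length and is fixed by $\mathcal U$. Hence $\operatorname{dist}(\xi,L^2_0)\le\operatorname{dist}(\xi,L^2_n)$, which tends to $0$.

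*Each $\xi\in\mathcal S$ is Bochner integrable.* Choose $M$ so that $\Omega_M=\{\|\xi\|\le M\}$ has positive measure. By (3.3), (3.4) and (3.2),
$$\int_{\Omega_M}\|\xi\circ\sigma^n\|\,d\nu=\int_{\Omega_M}\sum_{|w|=n}\|T_w\xi\|\,d\nu\le CM.$$
Average over $n$. Birkhoff's theorem and Fatou's lemma give $\int\|\xi\|\,d\nu<\infty$.

Put $\Psi(\xi)=\int\xi\,d\nu$. For $|w|=n$, (3.3) and (3.4) give
$$T_w\Psi(\xi)=\int_{\{\omega_{-n}\cdots\omega_{-1}=w\}}\xi\,d\nu.$$
Summing over words of length one gives $\mathcal T\Psi(\xi)=\Psi(\xi)$. If $\Psi(\xi)=0$, all these integrals vanish, so $\xi=0$. Thus $\Psi$ is injective.

*The map $\Psi$ is onto.* Let $\mathcal Tu=u$ with $N(u)=1$. Then $\nu_u[w]\le\sum_a\nu_u[aw]$, and both sides sum to $1$ over the words of a given length. So $\nu_u$ is shift-invariant, and we extend it to $\Omega$. The bound $\nu_u[w]\le C\|T_w\|$ implies $h(\nu_u)+\chi_T(\nu_u)\geq0$. Almost all its ergodic components are thus maximal, and $\nu_u=\nu$. Put
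$$\xi_n(\omega)=\frac{T_wu}{\nu[w]},\qquad w=\omega_{-n}\cdots\omega_{-1}.$$
Since $\mathcal Tu=u$, and $T_wu=0$ when $\nu[w]=0$, this is an $\mathcal H$-valued martingale with mean $u$. It is bounded in $L^1$ by (3.2), so it converges almost everywhere to an integrable $\xi$. As $N(\xi_n)=1$, dominated convergence gives $N(u-\int\xi\,d\nu)=0$. Hence $u=\int\xi\,d\nu$.

Passing to the limit in
$$T_{\omega_0}\xi_n(\omega)=\frac{\nu[w\omega_0]}{\nu[w]}\,\xi_{n+1}(\sigma\omega)$$
gives (3.4). Finally, $\xi(\omega)$ has the backward orbit $\xi(\sigma^{-n}\omega)/\prod_{k=1}^ng(\sigma^{-k}\omega)$. Its growth rate is at most $h(\nu)$, because $\|\xi\|$ is integrable. So $\xi(\omega)\in Y(\omega)$ by (2.3), and $\xi\in\mathcal S$. ∎

## 4. Resolvent acting on sections

### 4.1. A transfer operator on the cross-section

Follow an orbit, and at each crossing $y$ of $S$ stop with probability $q(y)$. The letters will be the pairs $a=(i,j)$ of consecutive stopping discs.

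If $y\in S_i$ and $\varphi_ty\in S_j$ for some $0<t<2L$, put
$$\tau_a(y)=t,\qquad f_a(y)=\varphi_ty,\qquad p_a(y)=q(\varphi_ty)\prod_{0<t'<t}\big(1-q(\varphi_{t'}y)\big).$$
Otherwise put $p_a(y)=0$. The product has finitely many factors different from $1$, and it vanishes if $t>L$. The function $p_a$ is smooth. Near its support, $\tau_a$ is smooth and $f_a$ is a diffeomorphism onto its image. Define, on distributional sections over $S$ supported in $\operatorname{supp}q$,
$$(T_a(\lambda)v)(f_ay)=p_a(y)\,e^{-\lambda\tau_a(y)}A_{\tau_a(y)}(y)\,v(y),\qquad \mathcal T(\lambda)=\sum_aT_a(\lambda).$$

Choose $\psi\in C_c^\infty((-\epsilon,\epsilon))$ with $\int\psi=1$ and $\psi(0)>0$. Define $\iota v$ on $\mathcal M$ by $(\iota v)(\varphi_ty)=\psi(t)A_t(y)v(y)$, and let
$$\mathcal H=\{v\in\mathcal D'(S,\mathcal E):\ \operatorname{supp}v\subset\operatorname{supp}q,\ \iota v\in\mathcal H^r\},\qquad\|v\|=\|\iota v\|_{\mathcal H^r}.$$
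The map $\iota$ identifies $\mathcal H$ with a closed subspace of $\mathcal H^r$. A direct computation gives $\iota T_av=\int e^{t\mathbf P}(b_a(t,\cdot)\iota v)\,dt$, where
$$b_a(t,\varphi_{t'}y)=p_a(y)\,e^{-\lambda\tau_a(y)}\,\psi\big(t+t'-\tau_a(y)\big)\,\psi_1(t',y).$$
Here $\psi_1$ is a cutoff supported in $|t'|<2\epsilon$ and equal to $1$ near the support of every $\iota v$. We have $t>\epsilon$ on the support of $b_a$. So $T_a(\lambda)$ is bounded on $\mathcal H$ and holomorphic in $\lambda$. By Lemma 2.1, for $\lambda$ in any given compact set we may choose $r$ so large that
$$\sum_a\|T_a(\lambda)\|_{\rm ess}\le\tfrac12.\tag{4.1}$$
We also take $r>n+1$, and large enough for (A2).

**Lemma 4.1.** *Let $\zeta_1(z),\dots,\zeta_d(z)$ be the eigenvalues of $\mathcal T(\lambda_0+z)$ that tend to $1$ as $z\to0$, with multiplicity. Then $m(\lambda_0)$ is the order of vanishing of $\prod_j(1-\zeta_j(z))$ at $z=0$.*

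*Proof.* Let $\mathcal R=\mathbb C[z]/(z^k)$, and view $\lambda=\lambda_0+z$ as an element of $\mathcal R$. We show that the kernel of $\mathbf P-\lambda$ on $\mathcal H^r\otimes\mathcal R$ is isomorphic to the kernel of $1-\mathcal T(\lambda)$ on $\mathcal H\otimes\mathcal R$.

Let $(\mathbf P-\lambda)u=0$. In the flow box of $S$ we have $u(\varphi_ty)=e^{-\lambda t}A_t(y)u_S(y)$ for a distribution $u_S$. Put $v=qu_S$. Then
$$\iota v=\psi(t)e^{\lambda t}q(y)\,u,\tag{4.2}$$
so $v\in\mathcal H\otimes\mathcal R$. The telescoping identity
$$\sum_{t>0}q(\varphi_{-t}y)\prod_{0<t'<t}\big(1-q(\varphi_{-t'}y)\big)=1$$
gives $\mathcal T(\lambda)v=v$. The map $u\mapsto v$ is injective, since every orbit meets $\{q>0\}$.

Conversely, let $\mathcal T(\lambda)v=v$. Off $\operatorname{supp}q$, define $u$ by the finite sum over crossings of $S$
$$u(x)=\sum_{t>0}\ \prod_{0<t'<t}\big(1-q(\varphi_{-t'}x)\big)\,e^{-\lambda t}A_t(\varphi_{-t}x)\,v(\varphi_{-t}x).$$
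It solves $(\mathbf P-\lambda)u=0$ there. Its traces $u^-$ and $u^+$ just before and after $S$ satisfy $u^+=(1-q)u^-+v$ and $qu^-=\mathcal T(\lambda)v=v$. Hence $u^+=u^-$, and $u$ extends to a global solution with $qu_S=v$. By (4.2), $u$ is locally in $\mathcal H^r\otimes\mathcal R$ near $\{q>0\}$. By invariance and (A1), this holds everywhere.

The first kernel has dimension $\dim\ker(\mathbf P-\lambda_0)^k$, which equals $m(\lambda_0)$ for large $k$. By analytic perturbation theory, $\mathcal T(\lambda_0+z)$ is holomorphically conjugate to the direct sum of a matrix with eigenvalues $\zeta_j(z)$ and an operator whose spectrum avoids $1$. The Smith normal form shows that, for large $k$, the second kernel has dimension $\operatorname{ord}_0\prod_j(1-\zeta_j)$. ∎

### 4.2. The top Oseledets bundle

Let $\Omega_0\subset\Omega$ be the closed invariant set of those $\omega$ for which there is a chain with $y_k\in\operatorname{supp}q\cap\operatorname{supp}p_{\omega_k}$ and $y_{k+1}=f_{\omega_k}y_k$ for all $k\in\mathbb Z$. The chain is unique by (S1), and we write $y(\omega)=y_0$. If $\omega\notin\Omega_0$, then by compactness $T_w=0$ for some subword $w$ of $\omega$. So an ergodic $\nu$ with $\chi_T(\nu)>-\infty$ is carried by $\Omega_0$.

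Define the finite-dimensional maps
$$B_a(y)=p_a(y)\,e^{-\lambda\tau}\exp\Big(\int_0^\tau J^s(\varphi_ty)\,dt\Big)A_\tau(y),\qquad\tau=\tau_a(y).$$
Let $B^n_\omega(y)$ be their product along the chain that starts at $y$ and follows $\omega_0\cdots\omega_{n-1}$. Taking $y=y(\omega)$ gives a cocycle $B$ over $\Omega_0$, with top exponent $\chi_B(\nu)$.

**Lemma 4.2.** *Let $\nu$ be ergodic on $\Omega_0$. Then $\chi_B(\nu)\le\chi_T(\nu)$. If $\chi_T(\nu)>\kappa_T(\nu)$, then equality holds, and the top bundles of $T$ and $B$ are isomorphic as measurable cocycles.*

*Proof.* **Distributions carried by an unstable leaf.** Write $W=W(y(\omega))$ as $\{x''=\gamma(x')\}$. An element $v\in\mathcal H$ supported in $W$ is a finite sum
$$v=\sum_{|\beta|\le k}v_\beta(x')\,\delta^{(\beta)}\big(x''-\gamma(x')\big).$$
We call the least such $k$ its *order*. Trivialize $\mathcal E$ on the flow box invariantly under $A_t$. Up to a constant, $v_\beta$ is then the push-forward of $(x''-\gamma(x'))^\beta\iota v$ under the map $x'$. By (S3) and (A3), this push-forward is bounded from sections in $\mathcal H^r$ supported in a fixed compact part of the box to $H^r\subset C^1$. Therefore
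$$v_\beta\in C^1,\qquad\|v_0\|_{C^0}\le C\|v\|,\tag{4.3}$$
with $C$ independent of $\omega$. Conversely, if $v_0$ is smooth on $W$ and supported in $\operatorname{supp}q$, then $v_0\,\delta(x''-\gamma(x'))\in\mathcal H$. This follows from (A3), since its image under $\iota$ is a smooth density on a piece of weak unstable manifold.

The normal bundle of $W$ in $S$ is canonically $E_s$. The coefficients of order $k$ form the *leading coefficient* of $v$, a section over $W$ of $\mathcal E\otimes\operatorname{Sym}^kE_s\otimes|\det E_s|$. We trivialize the last factor by the metric. The operator $T_{\omega_0}$ sends $v$ to a distribution of order at most $k$ carried by $W(y(\sigma\omega))$. By the change of variables formula, it acts on the leading coefficient at $y$ by
$$B_{\omega_0}(y)\otimes\operatorname{Sym}^k\big(d\varphi_\tau|_{E_s(y)}\big).\tag{4.4}$$

**A uniform bound.** Let $W_n(\omega)$ be the set of $y\in W$ that follow $\omega$ for $n$ steps. For almost every $\omega$,
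$$\limsup_n\frac1n\log\sup_{y\in W_n(\omega)}\|B^n_\omega(y)\|\le\chi_B(\nu).\tag{4.5}$$
To see this, cut the product into blocks of length $j$ and fix $\delta>0$. By (S2) and uniform continuity, all but boundedly many blocks have norm at most $\delta$ plus the norm of the corresponding block along the chain of $y(\omega)$. Birkhoff's theorem, averaged over the $j$ ways of cutting, bounds the left side of (4.5) by $\frac1j\int\log(\|B^j\|+\delta)\,d\nu$. Let $\delta\to0$ and then $j\to\infty$.

**The lower bound.** We may assume $\chi_B>-\infty$. Then $q(y(\omega))>0$ almost everywhere. For $e\in\mathcal E_{y(\omega)}$ choose $v_e\in\mathcal H$ of order zero, linear in $e$, with leading coefficient $e$ at $y(\omega)$. By (4.3) and (4.4),
$$|B^n_\omega(y(\omega))e|\le C\|T^n_\omega v_e\|.\tag{4.6}$$
Hence $\chi_B\le\chi_T$.

**The isomorphism.** Assume $\chi_T>\kappa_T$. By (2.3) and (S1), the elements of $Y(\omega)$ are supported in $W$. Their maximal order $k$ is non-increasing along orbits, hence almost everywhere constant. The elements of order less than $k$ form an invariant subbundle $Y^-$. The supremum of the leading coefficient is a measurable norm on $Y/Y^-$. By (R), (4.4) and (4.5),
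$$\chi_T\le\chi_B-ck.$$
So $k=0$ and $\chi_T=\chi_B$.

Evaluation of the leading coefficient at $y(\omega)$ intertwines $T|_Y$ with $B$. Suppose that $v\ne0$ is in its kernel. By (4.3) and (S2), its coefficient is $O(e^{-cn})$ on $W_n(\omega)$. Then (R) and (4.5) give $\chi_T\le\chi_B-c$, which is false. So evaluation is injective.

By recurrence, its image is an invariant subbundle on which all exponents equal $\chi_B$. The image therefore lies in the top bundle of $B$. By (4.6), the map $e\mapsto v_e$ embeds that top bundle in $\mathcal H/Z(\omega)$. The dimensions thus agree. ∎

### 4.3. Lifting invariant measures

Let $R:S\to S$ be the first return map. A point $\omega\in\Omega_0$ determines $y=y(\omega)$ and a sequence $s\in\{0,1\}^{\mathbb Z}$, where $s_k=1$ if the $k$-th crossing of $S$ is one of the stops of the chain. The map $\omega\mapsto(y,s)$ is injective. It conjugates $\sigma$ to the map induced by $R\times\sigma$ on $\{s_0=1\}$.

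An ergodic $\nu$ on $\Omega_0$ is therefore induced from an ergodic measure $\tilde\nu$ on $S\times\{0,1\}^{\mathbb Z}$. The marginal $\mu_S$ of $\tilde\nu$ on $S$ suspends to an ergodic measure $\mu$ of the flow. Put $\bar\tau=\int\tau_{\omega_0}(y(\omega))\,d\nu\in[4\epsilon,L]$.

Conversely, let $\mu$ be ergodic. Draw $y$ according to $\mu_S$, and then draw the $s_k$ independently, with $s_k=1$ with probability $q(R^ky)$. This is a factor of the product of $\mu_S$ with the Bernoulli shift on $[0,1]^{\mathbb Z}$, so it is ergodic. Inducing on $\{s_0=1\}$ gives an ergodic measure $\nu(\mu)$ on $\Omega_0$, which projects to $\mu$.

**Lemma 4.3.** *For $\nu$ ergodic on $\Omega_0$,*
$$h(\nu)+\chi_B(\nu)\le\bar\tau\Big(h(\mu)+\chi(\mu)+\int J^s\,d\mu-\operatorname{Re}\lambda\Big),$$
*with equality if and only if $\nu=\nu(\mu)$. In that case the top bundle of $B$ is $F_\mu(y(\omega))$.*

*Proof.* Write $q_1=q$, $q_0=1-q$ and $c_0=\tilde\nu(s_0=1)$. The weight $p_{\omega_0}(y)$ is the product of the $q_{s_k}(R^ky)$ over $k\geq1$ up to the next stop. Hence
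$$\chi_B(\nu)=c_0^{-1}\int\log q_{s_0}(y)\,d\tilde\nu+\bar\tau\Big(\chi(\mu)+\int J^s\,d\mu-\operatorname{Re}\lambda\Big).$$
The formulas of Abramov and Abramov–Rokhlin give
$$h(\nu)=c_0^{-1}h(\tilde\nu)=\bar\tau\,h(\mu)+c_0^{-1}H_{\tilde\nu}\big(s_0\mid y,(s_k)_{k<0}\big).$$
By Jensen's inequality,
$$H_{\tilde\nu}\big(s_0\mid y,(s_k)_{k<0}\big)+\int\log q_{s_0}(y)\,d\tilde\nu\le0.$$
Equality holds exactly when the conditional law of $s_0$ is $(q_0(y),q_1(y))$, which means that $\nu=\nu(\mu)$. In that case $B$ is almost everywhere a nonzero scalar multiple of $A_\tau$, and the logarithm of the modulus of this scalar is integrable. ∎

The next lemma shows that the added randomness creates no positive lines.

**Lemma 4.4.** *Let $\operatorname{Im}\lambda=\theta$ and $\nu=\nu(\mu)$. Suppose that, for some measurable $g>0$, the cocycle $B/g$ is unitary on every composition factor of $F_\mu(y(\omega))$ over $\nu$. Then the number of positive lines among these factors is $m_\mu(\theta)$.*

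*Proof.* Let $\tau(y)$ be the first return time, and consider the cocycle $C(y)=e^{-i\theta\tau(y)}A_{\tau(y)}(y)$ on $F_\mu$. We view it over three ergodic systems, each an extension of the previous one:
$$\mathcal X_0=(S,\mu_S),\qquad\mathcal X_1=(S\times\{0,1\}^{\mathbb Z},\tilde\nu),\qquad\mathcal X_2=\mathcal X_0\times([0,1]^{\mathbb Z},\mathrm{Leb}).$$
By §2.2, $m_\mu(\theta)=\operatorname{pos}_{\mathcal X_0}\le\operatorname{pos}_{\mathcal X_1}\le\operatorname{pos}_{\mathcal X_2}$, and the number to be computed is $\operatorname{pos}_{\mathcal X_1}$. It suffices to show that a composition factor $G$ over $\mathcal X_0$ with $\operatorname{pos}_{\mathcal X_2}(G)>0$ is itself a positive line.

Write points of $\mathcal X_2$ as $(y,b)$. The map $(y,b)\mapsto(y,\sigma b)$ commutes with the dynamics and preserves $G$ and $C$. It therefore preserves the sum of all minimal invariant subbundles of $G$ over $\mathcal X_2$. By ergodicity of $\sigma$, this sum does not depend on $b$. It is thus all of $G$, so $G$ is a direct sum of irreducible subbundles over $\mathcal X_2$.

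The unitarity hypothesis passes to $\mathcal X_1$ and $\mathcal X_2$. So $C|_G$ divided by a positive function is unitary for a measurable metric over $\mathcal X_2$. Taking determinants and rescaling the metric, we may take this function to be $g_G=|\det C|_G|^{1/\dim G}$, which depends only on $y$.

The sections of $G$ over $\mathcal X_2$ that are invariant under $C/g_G$ form a nonzero finite-dimensional space. The shift of $b$ acts on this space, and so it has an eigenvector: $\xi(y,\sigma b)=c\,\xi(y,b)$. A Bernoulli shift has no non-constant eigenfunctions, so $\xi$ does not depend on $b$. It spans a positive line over $\mathcal X_0$, which equals $G$ by irreducibility. ∎

### 4.4. Resonances on the critical line

*Proof of Theorem 1.* Put $x=\operatorname{Re}\lambda-P(A)$, and choose $r$ so that (4.1) holds. If $\chi_T(\nu)\le\kappa_T(\nu)$, then $h(\nu)+\chi_T(\nu)\le-\log2$ by (2.2). For the other ergodic $\nu$, Lemmas 4.2 and 4.3 apply. By (2.1),
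$$\log\rho(T(\lambda))\le\begin{cases}\max(-\log2,\,-4\epsilon x)&\text{if }x\geq0,\\ L|x|&\text{if }x\le0.\end{cases}\tag{4.7}$$
The spectral radius of $\mathcal T(\lambda)$ is at most $\rho(T(\lambda))$. For $x>0$ it is less than $1$, and Lemma 4.1 proves part 2.

Now let $\lambda_0=P(A)+i\theta$. Apply Lemmas 4.2 and 4.3 to $\nu(\mu)$, with $\mu$ approaching the supremum (1.1). This shows that $\rho(T(\lambda_0))=1$. The same lemmas show that the maximal measures of $T(\lambda_0)$ are exactly the $\nu(\mu)$ with $\mu$ realizing (1.1). Maximal measures exist by (2.1), and there are finitely many by Proposition 3.1. This proves part 1.

By Proposition 3.1 and Lemmas 4.2 and 4.4, the eigenvalue $1$ of $\mathcal T(\lambda_0)$ has algebraic multiplicity
$$d=\sum_jm_{\mu_j}(\theta).$$
Let $\zeta_1(z),\dots,\zeta_d(z)$ be as in Lemma 4.1. By (4.7), $|\zeta_j(z)|\le1+C|z|$ for all small $z$, and $|\zeta_j(z)|\le1-cz$ for small $z>0$. In particular $\zeta_j\not\equiv1$, so it has a Puiseux expansion
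$$\zeta_j(z)=1+c_jz^{\alpha_j}+\cdots,\qquad c_j\ne0,\quad\alpha_j>0.$$
On a suitable ray and branch, $c_jz^{\alpha_j}$ is positive. The first bound therefore forces $\alpha_j\geq1$. The second forces $\alpha_j\le1$. So $\prod_j(1-\zeta_j)$ vanishes to order exactly $d$, and Lemma 4.1 gives $m(\lambda_0)=d$. ∎

## 5. Acting on the bundle of $k$-forms

*Proof of Theorem 2.* **Part 1.** The $k$-forms annihilated by $\iota_X$ form a smooth bundle, identified with $\Lambda^k(E_s\oplus E_u)^*\otimes\mathbb C$. The lift is
$$A_t(x)=e^{\int_0^tV(\varphi_{t'}x)dt'}\,\Lambda^k\big(d\varphi_t(x)^{-1}\big)^{T}.$$
Hence $\chi(\mu)=\int V\,d\mu-(\ell_1+\dots+\ell_k)$, while $\int J^s\,d\mu=\ell_1+\dots+\ell_{d_s}$. So $P(A)=P_k(V)$, and Theorem 1 applies. The last inequality follows from $|\ell_i|\geq\vartheta$.

**Part 2.** Let $G_\mu$ be the sum of the Oseledets spaces in the statement. If $\ell_k<\ell_{k+1}$, then $F_\mu$ is the line $\Lambda^kG_\mu^*\otimes\mathbb C$. An invariant orientation makes it $0$-positive. Conversely, normalize a $0$-positive section to unit length and write it as $f\omega$, with $\omega$ a real unit section. Then $f^2$ is invariant, hence constant. A constant multiple of $f\omega$ is therefore real, and it defines an invariant orientation.

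**Part 3.** A dominated splitting is Hölder continuous, and $\ell_1+\dots+\ell_k=\int J^G\,d\mu$. So $P_k(V)$ is the pressure of the Hölder potential $V+J^s-J^G$. For a transitive Anosov flow, such a potential has a unique equilibrium state $\mu$. It is ergodic, and it is weakly mixing if the flow is mixing ([BR], [FH, Theorem 7.3.6]). Since $F_\mu=\Lambda^kG^*\otimes\mathbb C$ is a line, (1.2) is at most one.

Let $\widetilde{\mathcal M}$ be the orientation double cover of $G$, and $\tilde\mu$ the symmetric lift of $\mu$. The line $F_\mu$ is $\theta$-positive exactly when there is an odd measurable function $f:\widetilde{\mathcal M}\to\mathbb S^1$ with $f\circ\varphi_t=e^{-i\theta t}f$.

If $G$ is orientable, such an $f$ exists for $\theta=0$. If not, $\widetilde{\mathcal M}$ is connected. The lifted Anosov flow has dense periodic orbits, so it is transitive. The measure $\tilde\mu$ is an equilibrium state of the lifted potential, so it is ergodic. Hence no such $f$ exists for $\theta=0$.

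Finally, $f^2$ descends to an eigenfunction for $\mu$ with frequency $2\theta$. If the flow is mixing, this forces $\theta=0$.

**Part 4.** Here $d_s=2$, the exponents are $-1,-1,1,1$, and the topological entropy is $2$. So $P_1(0)=1$. The bundles $E_u^*$ and $E_s^*$ are smooth, and $A_t$ acts on them by $e^{t}$ and $e^{-t}$ times parallel transport.

Their complexified sections are pairs of functions on the frame bundle $\Gamma\backslash\mathrm{PSL}_2(\mathbb C)$, of weights $\pm1$ under $\mathrm{SO}(2)$. Such functions have mean zero, and parallel transport acts on them by the frame flow. This flow mixes smooth functions at a uniform exponential rate $c>0$ [Mo, KM]. Thus, for smooth $u$ and $v$,
$$|\langle e^{t\mathbf P}u,v\rangle|\le C_{u,v}\,e^{(1-c)t}.$$
Taking Laplace transforms shows that the resolvent has no pole in $\{\operatorname{Re}\lambda>1-c\}$. ∎

## 6. Equilibrium states

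*Proof of Corollary 1.* Tensor $A$ with the lift on $d_s$-forms for $V=0$. The top exponent becomes $\chi(\mu)-\int J^s\,d\mu$, so part 1 of Theorem 1 gives the first assertion.

For the second, let $f$ be a hyperbolic automorphism of $\mathbb T^2$ with eigenvalues $\beta>1$ and $\beta^{-1}$. Let $\mathcal F$ be its set of fixed points. Replacing $f$ by a power makes $\mathcal F$ as large as we wish.

Choose a smooth map $\xi:\mathbb T^2\to\mathbb C^2$ that vanishes exactly on $\mathcal F$, and that equals $(x^2,y^2)$ in eigencoordinates centered at each point of $\mathcal F$. It exists because $\mathbb C^2\setminus\{0\}$ is simply connected. For $z\notin\mathcal F$, the matrices $A\in\mathrm{SL}_2(\mathbb C)$ with $A\xi(z)=\xi(fz)$ form an affine line. Near $\mathcal F$, the matrix $\operatorname{diag}(\beta^2,\beta^{-2})$ is such a solution. A partition of unity therefore gives a smooth $A:\mathbb T^2\to\mathrm{SL}_2(\mathbb C)$ with
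$$A(z)\xi(z)=\xi(fz)\quad\text{everywhere},\qquad A=\operatorname{diag}(\beta^2,\beta^{-2})\quad\text{near }\mathcal F.$$

Suspend $(f,A)$ with constant roof $1$. Then $\int J^s\,d\mu=-\log\beta$ and $h(\mu)\le\log\beta$ for every $\mu$. If an ergodic $\mu$ is not carried by the orbits of $\mathcal F$, then $\xi$ has exponent zero by recurrence. Since $\det A=1$, we get $\chi(\mu)=0$, and the functional in (1.1) is at most $0$.

On the orbit of a point of $\mathcal F$, the functional equals $\log\beta$, and the top bundle is a $0$-positive line. Hence $P(A)=\log\beta$, and Theorem 1 gives $l=m(P(A))=\#\mathcal F$. ∎
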